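\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}

\title{Partial regularity for the crack set minimizing the Griffith energy in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension $n\ge2$ and for every elasticity tensor, the crack of a Griffith minimizer or almost-minimizer is a $\mathcal C^{1,\gamma}$ hypersurface outside a closed set of dimension less than $n-1$. No topological assumption is made. The strain of a minimizer is locally in $L^p$ for some $p>2$. We also show that a flat crack with small elastic energy can be singular, and that the plane carries a global minimizer with no Mumford--Shah counterpart.
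\end{abstract}

\maketitle

\section{Introduction}

In the model of brittle fracture of Francfort and Marigo \cite{FM}, an elastic body $\Omega\subset\R^n$ balances its stored energy against the area of its crack. It minimizes the Griffith energy
$$\G(u,K)=\int_{\Omega\setminus K}\mathbf Ae(u):e(u)\,dx+\HH^{n-1}(K),$$
where $K$ is the crack, $u:\Omega\setminus K\to\R^n$ is the displacement, $e(u)=(\nabla u+\nabla u^T)/2$, and $\mathbf A$ is a symmetric positive definite operator on symmetric matrices. Minimizers with Dirichlet data exist in every dimension, and their cracks are closed, rectifiable and Ahlfors regular \cite{CC,CC2,CCI,CFI}. Smoothness of the crack almost everywhere has been known only in the plane.

Our main result removes this restriction. The definitions are recalled in Section~\ref{s2}; minimizers correspond to $h_0=0$.

\begin{theorem}\label{main}
Let $n\ge2$, let $\Omega\subset\R^n$ be open, and let $(u,K)$ be an almost-minimizer in $\Omega$ with gauge $h(t)=h_0t^\alpha$, where $h_0\ge0$ and $\alpha\in(0,1)$. Let $\Sigma$ be the relatively closed set of points of $K$ near which $K$ is not a $\mathcal C^{1,\alpha/2}$ hypersurface.
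\begin{enumerate}
\item[(i)] $\dim_\HH\Sigma\le n-1-\sigma$ for some $\sigma=\sigma(n,\mathbf A,\alpha)>0$.
\item[(ii)] If $h_0=0$, then $e(u)\in L^p_\loc(\Omega)$ for some $p=p(n,\mathbf A)>2$.
\item[(iii)] The points $x\in\Sigma$ at which $r^{1-n}\int_{B(x,r)}|e(u)|^2\to0$ as $r\to0$ form a set of dimension at most $n-2$. Hence $\dim_\HH\Sigma\le\max\{n-2,\,n-p/2\}$ whenever $e(u)\in L^p_\loc(\Omega)$.
\end{enumerate}
\end{theorem}

For the Mumford--Shah functional, flatness and small energy imply regularity \cite{AFP,D}. Moreover, the singular set of a planar global minimizer is now known to be empty, a line, a half-line or a triple junction \cite{De,OAI}. Both statements fail in elasticity.

\begin{theorem}\label{hinge}
Let $n=2$ and let $\mathbf A$ be arbitrary.
\begin{enumerate}
\item[(i)] For every $\eps>0$ there is a minimizer $(u,K)$ in the unit disc such that $\int|e(u)|^2\le\eps$, the set $K$ is within Hausdorff distance $\eps$ of a diameter, and $0\in\Sigma$.
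\item[(ii)] There is a global minimizer whose crack is nonempty and is not a line, a half-line or a triple junction.
\end{enumerate}
\end{theorem}

\subsection*{Comments about the main result}

Babadjian, Iurlano and Lemenant \cite{BIL} proved $\mathcal C^{1,\alpha}$ regularity almost everywhere for $n=2$, isotropic $\mathbf A$, and isolated connected components of $K$. Labourie and Lemenant added a dimension bound and higher integrability for connected planar cracks \cite{LL1}. They also proved an $\eps$-regularity theorem in any dimension for cracks that are assumed to separate a ball \cite{LL2}. Friedrich, Labourie and Stinson \cite{FLS1,FLS3} removed all topological assumptions in the plane, where they obtained (i) and (ii) of Theorem~\ref{main}. Their proof uses a piecewise Korn inequality which is available only for $n=2$. Labourie \cite{L} proved uniform rectifiability in any dimension.

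Most recently, Labourie, Lemenant and Nahon \cite{LLN} gave a full description of connected planar cracks for isotropic $\mathbf A$. They record partial regularity in higher dimensions as open. Theorem~\ref{main} settles this question, including the physical case $n=3$.

Theorem~\ref{hinge}(ii) shows that the classification of global minimizers in \cite{LLN} is false without connectedness. It is observed in \cite[Section 2.2]{FLS1} that the proof given there needs a hypothesis on the jump of $u$, rather than on its energy. Theorem~\ref{hinge}(i) shows that this is unavoidable.

The expected optimal bound is $\dim_\HH\Sigma\le n-2$, with $\Sigma$ discrete in the plane. We do not prove this. Theorem~\ref{main}(iii) gives the bound $n-2$ on the part of $\Sigma$ with no elastic energy density, and reduces the general bound to showing that $e(u)\in L^p_\loc$ for all $p<4$.

\subsection*{Comments about the proof}

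The known obstacle is the lack of a coarea formula for $e(u)$, which prevents one from filling the holes of $K$ with a set of small area. We never fill them. We use an excess decay scheme of De Giorgi type, as \cite{AFP} does in the scalar case, for a single quantity: the tilt of $K$ plus the elastic energy. Three points make this possible.

\emph{(i) Only projections of the holes matter.} Our competitor is a Lipschitz graph, so all we need is a sharp lower bound on the area of $K$. This follows by projecting along almost vertical directions. If the jump of $u$ does not degenerate, the lines that miss $K$ have a measure which is negligible compared with the excess.

\emph{(ii) The tilt is controlled by comparison.} One competitor shows that the linearized crack is harmonic, that the linearized displacement is traction free, and that no energy concentrates. The Euler--Lagrange equation, which involves the full gradient of $u$, is not used.

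\emph{(iii) Korn's inequality is needed only in Lipschitz domains.} The crack is trapped between two Lipschitz graphs that coincide outside a small set.

The idea of slicing through holes in a slightly tilted direction comes from Labourie and Lemenant \cite{LL3}, who used it for density estimates. A normalized jump appears in \cite{D,FLS1,LL3}. The passage from $\eps$-regularity to Theorem~\ref{main} follows the scalar arguments of David and Rigot \cite{D,Ri}, De Philippis and Figalli \cite{DPF}, and Ambrosio, Fusco and Hutchinson \cite{AFH}; see also \cite{FLS3} and \cite[Proposition 6.7]{LL3}.

Theorem~\ref{hinge} comes from a hinge. If the two sides of a straight crack rotate by $\pm M$ about one of its points, then closing a gap of length $\ell$ at that point saves $\ell$ and costs only $CM^2\ell^2$.

\subsection*{Organization of the paper}

Section~\ref{s2} contains the definitions and the results that we quote. Section~\ref{s3} derives Theorem~\ref{main} from a flatness estimate, an initialization result and an excess decay estimate. The first two are proved in Section~\ref{s4} and the third in Section~\ref{s5}. Theorem~\ref{hinge} is proved in Section~\ref{s6}. The Appendix contains a covering lemma.

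\section{Statement of the problem}\label{s2}

\subsection{Notation}

We set $d=n-1$, $\HH=\HH^d$ and $W(\zeta)=\mathbf A\zeta:\zeta$. Points are written $x=(x',x_n)$, and $\pi(x)=x'$. We denote by $B_r\subset\R^n$ and $D_r\subset\R^d$ the open balls centered at $0$, and we set $Q_r=D_r\times(-r,r)$ and $Q_r^\pm=Q_r\cap\{\pm x_n>0\}$. A unit normal to a rectifiable set is denoted by $\nu$. Unless otherwise indicated, constants depend only on $n$, $\mathbf A$ and $\alpha$.

\medskip\noindent\textbf{Rigid motions.} A rigid motion is an affine map $a$ with skew-symmetric gradient. We put $\|a\|=|a(0)|+|\nabla a|$. If $a\ne0$, its zero set is empty or has codimension at least $2$.

Let $U$ be a bounded open set which is star-shaped with respect to a ball $B\subset U$, and let $a$ be the $L^2(B)$-projection of $u$ onto the rigid motions. Korn's inequality \cite{KO} gives
\begin{equation}\label{korn}
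\|u-a\|_{H^1(U)}\le C\|e(u)\|_{L^2(U)},
\end{equation}
where $C$ depends only on $n$, the diameter of $U$ and the radius of $B$.

\medskip\noindent\textbf{Slicing.} Fix $\xi\ne0$ and rigid motions $a^\pm$. The functions $a^\pm\cdot\xi$ are constant on lines parallel to $\xi$, and $\partial_\xi(u\cdot\xi)=e(u)\xi\cdot\xi$. Thus, on almost every such line, if the segment from $y$ to $z=y+\ell\xi$ misses $K$, then
\begin{equation}\label{slice}
|(a^+-a^-)(y)\cdot\xi|\le|\xi|\,|u-a^+|(z)+|\xi|\,|u-a^-|(y)+|\xi|^2\int_0^\ell|e(u)|(y+t\xi)\,dt .
\end{equation}

\subsection{Definition of the problem}

A \emph{pair} $(u,K)$ consists of a relatively closed set $K\subset\Omega$ and $u\in H^1_\loc(\Omega\setminus K;\R^n)$. Its energy in $U$ is denoted by $\G(u,K;U)$, and $e(u)$ is extended by $0$ on $K$. A \emph{competitor} in a ball $B\Subset\Omega$ is a pair which coincides with $(u,K)$ outside $B$.

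A pair with locally finite energy is an \emph{almost-minimizer} with gauge $h$ if $K$ is the support of $\HH|_K$ and
$$\G(u,K;B(x,r))\le\G(u',K';B(x,r))+h(r)r^d$$
for all $B(x,r)\Subset\Omega$ and all competitors $(u',K')$ in that ball. We always take $h(t)=h_0t^\alpha$. The solutions of the Dirichlet problem studied in \cite{BIL} are minimizers in this sense, once a negligible part of the crack is discarded. Almost-minimality is preserved by the rescaling $(r^{-1/2}u(x+r\,\cdot),(K-x)/r)$, the gauge becoming $h(r\,\cdot)$.

A \emph{topological minimizer} is defined with $h=0$, using only competitors for which $K'$ separates any two points of $\Omega\setminus(K\cup B)$ that $K$ separates. A \emph{global minimizer} is a topological minimizer in $\R^n$. A \emph{minimal set} is the crack of a topological minimizer with $u=0$.

We use the following known results.

\medskip\noindent\textbf{Density bounds.} There is $\eps_A>0$ such that, if $x\in K$, $B(x,r)\subset\Omega$ and $h(r)\le\eps_A$, then
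\begin{equation}\label{ahl}
C^{-1}r^d\le\HH(K\cap B(x,r))\le\G(u,K;B(x,r))\le Cr^d,
\end{equation}
see \cite{CCI,FLS2}. The set $K$ is rectifiable. This is part of the construction for the minimizers of \cite{CC,CC2}, and follows from \cite{L} in general.

\medskip\noindent\textbf{Limits} \cite[Theorem 2.7 and Lemma 3.3]{LL3}. Let $(u_k,K_k)$ be almost-minimizers with gauges $h_k\to0$, in open sets that eventually contain each compact subset of an open set $U$. Along a subsequence, there is a topological minimizer $(v,S)$ in $U$ such that $K_k\to S$ locally in Hausdorff distance and, as measures in $U$,
\begin{equation}\label{limit}
W(e(u_k))\,dx\wto W(e(v))\,dx,\qquad \HH|_{K_k}\wto\HH|_S .
\end{equation}
If moreover $e(u_k)\to0$ in $L^2_\loc(U\setminus S)$, then $e(v)=0$ and $S$ is a minimal set. In that case we call $(u_k,K_k)$ a \emph{rigid sequence} with limit $S$. By \eqref{limit}, $e(u_k)\to0$ in $L^2_\loc(U)$ along a rigid sequence.

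\medskip\noindent\textbf{Minimal sets.} A minimal set $S$ is minimal in Almgren's sense \cite[Remark 2.1]{LL3}, so it is a stationary varifold of multiplicity one. It has the following properties.
\begin{enumerate}
\item[(M1)] It is a smooth hypersurface outside a closed set of dimension at most $n-2$, see \cite{AFH}.
\item[(M2)] There is $\beta_0\in(0,\frac1{100})$ such that, if $S$ is minimal in $B_1$ and $0\in S\subset\{|x_n|\le\beta\}$ with $\beta\le\beta_0$, then $S$ coincides in $B_{1/2}$ with the graph of a function $f$ with $\|f\|_{\mathcal C^2}\le C\beta$. This is Allard's theorem \cite{All}; the area bound that it requires follows by comparison with a disc and a collar.
\item[(M3)] If $\nu=\pm e_n$ almost everywhere on $S$, then $S$ is locally invariant under horizontal translations. Indeed, stationarity gives $\int_S\partial_i\varphi\,d\HH=0$ for $i<n$ and all test functions $\varphi$.
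\end{enumerate}

\section{The main quantities and proof of the $\mathcal C^{1,\alpha/2}$ regularity}\label{s3}

\subsection{The flatness, the excess and the jump}

Let $x\in K$, let $B(x,r)\subset\Omega$, and let $m$ be a unit vector. We define the flatness, the normalized energy and the excess by
\begin{gather*}
\beta(x,r,m)=\frac1r\sup_{y\in K\cap B(x,r)}|(y-x)\cdot m|,\qquad \beta(x,r)=\min_m\beta(x,r,m),\\
\omega(x,r)=\frac1{r^d}\int_{B(x,r)}W(e(u))\,dy,\qquad
E(x,r,m)=\omega(x,r)+\frac1{r^d}\int_{K\cap B(x,r)}(1-|\nu\cdot m|)\,d\HH .
\end{gather*}
Since $1-|\nu\cdot m|=\frac12\min|\pm\nu-m|^2$, the bound \eqref{ahl} gives
\begin{equation}\label{turn}
E(x,r,m')\le2E(x,r,m)+C|m-m'|^2 .
\end{equation}

Suppose that the balls $B(x\pm\frac r2m,\frac r4)$ miss $K$. Let $a^\pm$ be the $L^2$-projections of $u$ onto the rigid motions in these balls, and let $a=a_{x,r,m}=a^+-a^-$. The normalized jump is
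$$\J(x,r,m)=r^{-1/2}\big(|a(x)|-2r|\nabla a|\big).$$
The condition $\J\ge1$ keeps the zeros of $a$, where a hinge may form, away from the ball. The quantities $\beta$, $\omega$, $E$ and $\J$ are invariant under rescaling.

\begin{lemma}\label{jump}
Let $\theta\in(0,1)$ and $\beta(x,r,m)\le\theta/100$. Let $y\in K$, $B(y,s)\subset B(x,r)$, $s\ge\theta r$ and $|m'-m|\le1/10$. Then $b=a_{y,s,m'}-a_{x,r,m}$ satisfies $|b(y)|+r|\nabla b|\le C_\theta\sqrt{r\,\omega(x,r)}$, and
$$\J(y,s,m')\ge(r/s)^{1/2}\J(x,r,m)-C_\theta\sqrt{\omega(x,r)} .$$
\end{lemma}

\begin{proof}
The balls $B(x\pm\frac r2m,\frac r4)$ and $B(y\pm\frac s2m',\frac s4)$ lie in the convex set $\{z\in B(x,r):\pm(z-x)\cdot m>\theta r/100\}$, which misses $K$. The first estimate follows from \eqref{korn} after rescaling. For the second, note that $|y-x|+2s\le2r$, so that $a=a_{x,r,m}$ satisfies $|a(y)|-2s|\nabla a|\ge|a(x)|-2r|\nabla a|$.
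\end{proof}

\subsection{The $\eps$-regularity theorem}

In the next two statements, $(u,K)$ is an almost-minimizer, $x\in K$ and $B(x,r)\subset\Omega$. They are proved in Sections~\ref{s4} and~\ref{s5} respectively.

\begin{proposition}[Flatness estimate]\label{flat}
There is $c_1>0$ such that, for every $\eta>0$, there is $\delta>0$ for which the following holds when $h(r)\le\delta$.
\begin{enumerate}
\item[(i)] If $\beta(x,r,m)\le\beta_0$ and $E(x,r,m)\le\delta$, then $\beta(x,r/2,m)\le\eta$ and
\begin{equation}\label{bil}
\dist(y,K)\le\eta r\quad\text{for all }y\in(x+m^\perp)\cap B(x,r/2).
\end{equation}
\item[(ii)] If $\beta(x,r,m)+\omega(x,r)\le\delta$, then \eqref{bil} holds, $E(x,r/2,m)\le\eta$, and $a=a_{x,r,m}$ satisfies $|a(x)|+r|\nabla a|\ge c_1\sqrt r$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Excess decay]\label{decay}
There is $C_0$ such that, for every $\theta\in(0,\frac1{16})$, there is $\eps_\theta>0$ with the following property. If $0<\eps\le\eps_\theta$ and
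$$\beta(x,r,m)\le\eps_\theta,\qquad E(x,r,m)\le\eps,\qquad h(r)\le\eps_\theta\,\eps,\qquad\J(x,r,m)\ge1,$$
then there is a unit vector $m'$ with $|m'-m|^2\le C_0\eps$ and $E(x,\theta r,m')\le C_0\theta\eps$.
\end{proposition}

We can now iterate.

\begin{theorem}\label{epsreg}
There is $\eps_0>0$ with the following property. Suppose that $x_0\in K$, $B(x_0,r)\subset\Omega$ and
\begin{equation}\label{good}
\beta(x_0,r,m)+\omega(x_0,r)+h(r)\le\eps_0,\qquad\J(x_0,r,m)\ge1 .
\end{equation}
Then $K$ coincides in $B(x_0,r/8)$ with a $\mathcal C^{1,\alpha/2}$ graph over $m^\perp$. Moreover, $\omega(x,t)\le C(t/r)^\alpha$ for all $x\in K\cap B(x_0,r/2)$ and $t\le r/4$.
\end{theorem}

A ball satisfying \eqref{good} for some $m$ will be called \emph{good}.

\begin{proof}
Fix $\theta<1/16$ with $C_0\theta\le\theta^\alpha$, and put $\kappa=\min\{\eps_\theta,\beta_0,\theta/100\}$. We take $\eps$ small in terms of these constants, and then $\eps_0$ small in terms of $\eps$.

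\emph{Step 1.} Let $x\in K\cap B(x_0,r/2)$, $r_j=\theta^jr/4$ and $m_0=m$. We construct unit vectors $m_j$ such that $|m_{j+1}-m_j|^2\le C_0\theta^{j\alpha}\eps$ and
\begin{equation}\label{ind}
\beta(x,r_j,m_j)\le\kappa,\qquad E(x,r_j,m_j)\le\theta^{j\alpha}\eps,\qquad\J(x,r_j,m_j)\ge1 .
\end{equation}
For $j=0$, this follows from Proposition~\ref{flat}(ii) in $B(x,r/2)$ and from Lemma~\ref{jump}.

Assume \eqref{ind} for some $j$. Since $h(r_j)\le\eps_0\theta^{j\alpha}\le\eps_\theta\theta^{j\alpha}\eps$, Proposition~\ref{decay} provides $m_{j+1}$ and the bound on $E$. Proposition~\ref{flat}(i) with $\eta=\kappa\theta$ gives $\beta(x,r_{j+1},m_j)\le\kappa/2$, hence $\beta(x,r_{j+1},m_{j+1})\le\kappa/2+\sqrt{C_0\eps}\le\kappa$. Lemma~\ref{jump} gives $\J(x,r_{j+1},m_{j+1})\ge\theta^{-1/2}-C_\theta\sqrt\eps\ge1$. This closes the induction.

\emph{Step 2.} The vectors $m_j$ converge to some $m(x)$ with $|m(x)-m|\le C\sqrt\eps$. By \eqref{turn},
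\begin{equation}\label{camp}
E(x,t,m(x))\le C\eps(t/r)^\alpha,\qquad E(x,t,m)\le C\eps\qquad\text{for all }t\le r/4 .
\end{equation}
We apply Lemma~\ref{lip} below, with $B(x_0,r/2)$ rescaled to $B_8$. By the second bound in \eqref{camp} its exceptional set is empty. So $K$ is the graph of a $\frac1{50}$-Lipschitz function $f$ in a cylinder containing $B(x_0,r/8)$. The first bound in \eqref{camp} is then Campanato's condition for $\nabla f\in\mathcal C^{0,\alpha/2}$. It also gives the bound on $\omega$.
\end{proof}

By Theorem~\ref{hinge}(i), the condition on $\J$ cannot be removed from \eqref{good}. It can be removed if the other quantities are small at all small scales.

\begin{corollary}\label{allscales}
There is $\kappa_0>0$ such that $\limsup_{r\to0}\big(\beta(x,r)+\omega(x,r)\big)>\kappa_0$ for all $x\in\Sigma$.
\end{corollary}

\begin{proof}
Suppose that the upper limit is at most $\kappa_0$. Let $r_j=4^{-j}$, with $j$ large, and let $m_j$ realize $\beta(x,r_j)$. If $\kappa_0$ is small, Proposition~\ref{flat}(ii) applies at scale $r_j$. By \eqref{bil} we can then choose the signs so that $|m_{j+1}-m_j|\le1/10$.

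Put $a_j=a_{x,r_j,m_j}$, $A_j=r_j^{1/2}|\nabla a_j|$ and $b_j=r_j^{-1/2}|a_j(x)|$. Lemma~\ref{jump} and Proposition~\ref{flat}(ii) give
$$A_{j+1}\le\tfrac12A_j+C\sqrt{\kappa_0},\qquad b_{j+1}\ge2b_j-C\sqrt{\kappa_0},\qquad A_j+b_j\ge c_1 .$$
Take $\kappa_0$ with $6C\sqrt{\kappa_0}\le c_1$. Eventually $A_j\le3C\sqrt{\kappa_0}$, so $b_j\ge3C\sqrt{\kappa_0}$, and therefore $b_j\to\infty$. Thus $\J(x,r_j,m_j)=b_j-2A_j\to\infty$. If also $\kappa_0<\eps_0$, then $B(x,r_j)$ is good for large $j$, and $x\notin\Sigma$.
\end{proof}

\subsection{Initialization of the main quantities}

The following result is proved in Section~\ref{s4}.

\begin{proposition}\label{init}
There is $c_2\in(0,1)$ such that every ball $B(x,r)\subset\Omega$ with $x\in K$ and $h(r)\le c_2$ contains a good ball of radius at least $c_2r$.
\end{proposition}

\subsection{Proof of Theorem~\ref{main}}

\emph{Proof of (i).} Fix $x_0\in K$. After rescaling, $B(x_0,8)\Subset\Omega$ and $h(8)\le\min\{c_2,\eps_A\}$. For $t\in(0,1)$ set
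$$F_t=\big(K\cap\overline B(x_0,1)\big)\setminus\bigcup\{B(y,s/8):B(y,s)\text{ is good and }s\ge t\}.$$
Let $x\in F_t$ and $\rho\in[t/c_2,1]$. Proposition~\ref{init} gives $y\in K\cap B(x,\rho)$ with $\dist(y,F_t)\ge c_2\rho/8$. By Lemma~\ref{cover}, $F_t$ is covered by $Ct^{\sigma-d}$ balls of radius $t$. Theorem~\ref{epsreg} shows that $\Sigma\cap\overline B(x_0,1)\subset F_t$ for every $t$, and (i) follows.

\medskip\emph{Proof of (ii).} We take $\alpha=1/2$ and keep the same notation. Let $L_t$ be the set of $z\in B(x_0,1/4)$ with $t/2\le\dist(z,K)<t$. For $z\in L_t$, let $x$ be a nearest point of $K$. Interior estimates for the system $\operatorname{div}\mathbf Ae(u)=0$ give
$$|e(u)(z)|^2\le Ct^{-1}\omega(x,2t)\le Ct^{-1}.$$
If $x\notin F_{\sqrt t}$, Theorem~\ref{epsreg} improves this to $|e(u)(z)|^2\le Ct^{-3/4}$.

By \eqref{ahl}, $|L_t|\le Ct$, and the part of $L_t$ within distance $2\sqrt t$ of a given point has measure at most $Ct^{1+d/2}$. Hence the points $z\in L_t$ with $x\in F_{\sqrt t}$ form a set of measure at most $Ct^{1+\sigma/2}$. Therefore
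$$\int_{L_t}|e(u)|^p\,dz\le C\big(t^{1+\sigma/2-p/2}+t^{1-3p/8}\big).$$
This is summable over dyadic $t$ if $p<\min\{2+\sigma,8/3\}$. Since $u$ is smooth away from $K$, (ii) follows.

\medskip\emph{Proof of (iii).} Let $\Sigma_0=\{x\in\Sigma:\omega(x,r)\to0\}$. Blow-up sequences at a point of $\Sigma_0$ have rigid subsequences.

By (M2) there is $\theta\in(0,1/4)$ such that $\beta_S(0,2\theta)\le\frac14\beta_S(0,1)$ for every minimal set $S\ni0$ with $\beta_S(0,1)\le\beta_0$. Let $\kappa=\min\{\beta_0,\theta\kappa_0\}$ and $x\in\Sigma_0$. For all small $r$,
$$\beta(x,r)\le\kappa\quad\Longrightarrow\quad\beta(x,\theta r)\le\kappa .$$
Otherwise, a blow-up limit $S$ would satisfy $\beta_S(0,1)\le\kappa\le2\beta_S(0,2\theta)$. So if $\beta(x,r)\le\kappa$ for one small $r$, then $\limsup_{r\to0}\beta(x,r)\le\kappa/\theta\le\kappa_0$, against Corollary~\ref{allscales}. Hence $\Sigma_0$ is the union of the sets
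$$G_i=\{x\in\Sigma_0:\ B(x,1/i)\subset\Omega,\ \beta(x,r)>\kappa\text{ for all }r\le1/i\}.$$

Suppose that $\HH^s(G_i)>0$ for some $s>n-2$. By \cite[2.10.19]{Fe} there are $x\in G_i$ and $r_k\to0$ such that the sets $\overline B_1\cap(G_i-x)/r_k$ have Hausdorff content $\HH^s_\infty$ bounded below. Along a subsequence, their closures converge to a compact set $G$ with $\HH^s_\infty(G)>0$, and $(K-x)/r_k$ converges to a minimal set $S\supset G$. We have $\beta_S(y,2r)\ge\kappa/2$ for all $y\in G$ and $r>0$. So $G$ consists of singular points of $S$, which contradicts (M1). Thus $\dim_\HH\Sigma_0\le n-2$.

Finally, let $e(u)\in L^p_\loc$, where we may assume $2<p\le4$. H\"older's inequality gives
$$\omega(x,r)\le C\Big(r^{p/2-n}\int_{B(x,r)}|e(u)|^p\Big)^{2/p}.$$
The right-hand side tends to $0$ for $\HH^{n-p/2}$-almost every $x$. Hence $\dim_\HH(\Sigma\setminus\Sigma_0)\le n-p/2$. \qed

\section{Proof of the flatness estimate}\label{s4}

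\subsection{Rigid sequences}

Let $(u_k,K_k)$ be a rigid sequence in $U$ with limit $S$. Let $B=B(y,r)\Subset U$ be a ball centered on $S$, in which $S$ is a smooth graph dividing $B$ into two connected open sets $V^\pm$. By Korn's inequality there are rigid motions $a_k^\pm$ such that $u_k-a_k^\pm\to0$ in $H^1_\loc(V^\pm)$. We write $a_k=a_k^+-a_k^-$.

\begin{lemma}\label{rigid}
\textup{(a)} For every such ball, $\liminf_k\|a_k\|>0$.

\textup{(b)} For every unit vector $m$, $(1-|\nu\cdot m|)\HH|_{K_k}\wto(1-|\nu\cdot m|)\HH|_S$ in $U$.
\end{lemma}

\begin{proof}
(a) Suppose that $a_k\to0$ along a subsequence. After subtracting $a_k^+$, we have $u_k\to0$ in $H^1_\loc(B\setminus S)$. Choose $s<r$ with $\HH(S\cap\partial B(y,s))=0$. Given $\delta>0$, cover this compact set by a finite union $O\Subset B$ of open balls with $\HH(\partial O)\le\delta$.

For some $t<s$, the compact set $\{t\le|x-y|\le s\}\setminus O$ misses $S$, and so it misses $K_k$ for large $k$. Let $\chi$ be smooth, equal to $0$ in $B(y,t)$ and to $1$ outside $B(y,s)$. We compare $(u_k,K_k)$ with
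$$u_k'=\chi u_k\mathbf 1_{U\setminus O},\qquad K_k'=\big(K_k\setminus(B(y,s)\cup O)\big)\cup\partial O .$$
The elastic energy of $u_k'$ in $B(y,s)$ tends to $0$. Hence $\HH(K_k\cap B(y,s))\le\delta+o(1)$. For small $\delta$ this contradicts \eqref{ahl}.

(b) By (M1) and \eqref{limit}, it suffices to argue in a ball $B$ as above, and along a subsequence. We may assume that $a_k/\|a_k\|\to b\ne0$. Let $\bar\nu$ be a continuous extension to $B$ of the normal of $S$, and let $\tau$ be a weak limit of $(1-|\nu\cdot\bar\nu|)\HH|_{K_k}$. It suffices to show that $\tau=0$. By \eqref{limit}, $\tau\le\HH|_S$.

Fix $x\in S\cap B$ and a small $\rho>0$. The vectors $\xi$ with $b\cdot\xi\equiv0$ form a proper subspace, so we can choose a unit vector $\xi$ outside it with $|\xi-\bar\nu(x)|\le\rho$. Consider the cylinder
$$T=\{x+z+t\xi:\ z\perp\xi,\ |z|<\rho,\ |t|<\rho\}.$$
Its two ends are compactly contained in $V^+$ and $V^-$.

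We apply \eqref{slice} to those segments joining the ends which miss $K_k$. As a function of $z$, the right-hand side tends to $0$ in $L^1$. By (a), the left-hand side has a positive lower limit wherever $b(x+z)\cdot\xi\ne0$, that is, for almost every $z$. So the set of such $z$ has measure tending to $0$. The area formula gives
$$\liminf_k\int_{K_k\cap T}|\nu\cdot\xi|\,d\HH\ge|D_\rho| .$$
On the other hand, $\limsup_k\HH(K_k\cap T)\le\HH(S\cap\overline T)=|D_\rho|+o(\rho^d)$ as $\rho\to0$. Therefore $\tau(B(x,\rho))\le\tau(T)=o(\rho^d)$. This holds for every $x\in S\cap B$, and so $\tau=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{flat}}

We argue by contradiction, with $x=0$, $r=1$, $m=e_n$ and $\delta\to0$. In both cases we obtain a rigid sequence in $B_1$ whose limit $S$ contains $0$.

In case (i), Lemma~\ref{rigid}(b) shows that $\nu=\pm e_n$ almost everywhere on $S$. By (M3), $S$ is a union of horizontal sections of $B_1$, at heights in $[-\beta_0,\beta_0]$. By (M2) there is only one. Thus $S=B_1\cap\{x_n=0\}$, and both conclusions hold for large $k$.

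In case (ii), $S\subset\{x_n=0\}$, so again $S=B_1\cap\{x_n=0\}$ by (M3). This gives \eqref{bil} for large $k$. Lemma~\ref{rigid}(b) gives $E(0,1/2,e_n)\to0$. Finally, suppose that no constant $c_1$ works. Then the sequence can be chosen with $\|a_{0,1,e_n}\|\to0$, which contradicts Lemma~\ref{rigid}(a). \qed

\subsection{Proof of Proposition~\ref{init}}

We first locate good balls along a rigid sequence.

\begin{lemma}\label{goodseq}
Let $(u_k,K_k)$ be a rigid sequence with limit $S$, and let $O$ be an open set meeting $S$. There are a smooth point $y$ of $S$, a radius $s>0$ and points $y_k\in K_k$ tending to $y$ such that, along a subsequence, $B(y_k,s)\subset O$ and $B(y_k,s)$ satisfies \eqref{good} with $m=\nu(y)$.
\end{lemma}

\begin{proof}
Take a ball $B\subset O$ as in Lemma~\ref{rigid}, and assume that $a_k/\|a_k\|\to b$. The zero set of $b$ is $\HH$-negligible, so there is $y\in S\cap B$ with $b(y)\ne0$. Let $m=\nu(y)$ and $y_k\to y$ with $y_k\in K_k$.

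For every small fixed $s$, we have $\limsup_k\beta(y_k,s,m)\le\eps_0/2$ and $\omega(y_k,s)\to0$. Also $a_{y_k,s,m}-a_k\to0$ for the appropriate orientation of $m$. If $s$ is so small that $4s|\nabla b|\le|b(y)|$, then
$$\liminf_k\J(y_k,s,m)\ge\tfrac12s^{-1/2}|b(y)|\liminf_k\|a_k\| .$$
By Lemma~\ref{rigid}(a), this exceeds $1$ for small $s$.
\end{proof}

For $\gamma\in(0,1)$ and $y\in K$, let
$$\omega_\gamma(y,t)=t^{-d}\int_{B(y,t)\cap\{\dist(\cdot,K)>\gamma t\}}W(e(u))\,dx .$$
There is $\gamma$ such that, whenever $\omega_\gamma(y,t)\le\gamma$ and $h(t)\le\gamma$, the ball $B(y,t)$ contains a good ball of radius at least $\gamma t$. Indeed, counterexamples with $\gamma=1/k$, rescaled to $B_1$, would have a rigid subsequence, and this contradicts Lemma~\ref{goodseq}.

Fix this $\gamma$, assume $h(r)\le\min\{\gamma,\eps_A\}$, and put $t_j=\gamma^jr/8$. Fubini's theorem and \eqref{ahl} give
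$$\int_{K\cap B(x,r/2)}\omega_\gamma(y,t_j)\,d\HH(y)\le C\int_{B(x,r)\cap\{t_{j+1}<\dist(\cdot,K)<t_j\}}W(e(u))\,dz .$$
The layers on the right are disjoint, so the sum over all $j$ is at most $Cr^d$. By the lower bound in \eqref{ahl}, for every $N$ there are $j<N$ and $y\in K\cap B(x,r/2)$ with $\omega_\gamma(y,t_j)\le C/N$. We choose $N\ge C/\gamma$ and obtain a good ball of radius at least $\gamma^Nr/8$. \qed

\section{Proof of the excess decay}\label{s5}

\subsection{Trapping the crack between two graphs}

In this section we work in $B_8$, and $K$ stands for $K\cap B_8$.

\begin{lemma}\label{lip}
There are $\delta_1,\delta_2>0$ with the following property. Let $0\in K$, $\tau=8\beta(0,8,e_n)$ and $E=E(0,8,e_n)$, and assume that $\tau+E+h(8)\le\delta_2$. Then there are $\frac1{50}$-Lipschitz functions $f^-\le f^+$ on $\R^d$, with $|f^\pm|\le\tau$, and a Borel set $Z\subset D_2$, such that:
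\begin{enumerate}
\item[(a)] $K\subset\{f^-(x')\le x_n\le f^+(x')\}$;
\item[(b)] over $D_2\setminus Z$, the functions $f^\pm$ agree and $K$ is their graph;
\item[(c)] $|Z|+\HH(K\cap\pi^{-1}(Z))+\int_{D_2}|\nabla f^+|^2\,dx'\le CE$.
\end{enumerate}
Moreover, $Z=\emptyset$ if $E(x,t,e_n)\le\delta_1$ for all $x\in K\cap\overline B_3$ and $t\le2$.
\end{lemma}

\begin{proof}
Let $\eta=\beta_0$, and let $\delta_1$ be the corresponding constant in Proposition~\ref{flat}. For $x\in K\cap\overline B_3$ define
$$r(x)=\sup\{t\in(0,2]:E(x,t,e_n)>\delta_1\},\qquad\sup\emptyset=0,$$
and let $G$ be the compact set $\{r=0\}$. We have $\delta_1r(x)^d\le8^dE$, so $r(x)$ is small when $\delta_2$ is small.

For $t\in[1,2]$ we have $\beta(x,t,e_n)\le2\tau\le\eta$. Applying Proposition~\ref{flat}(i) repeatedly, we find that
\begin{equation}\label{stop}
\beta(x,t,e_n)\le\eta\quad\text{and \eqref{bil} holds in }B(x,t),\qquad\text{for all }t\in(r(x),2].
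\end{equation}
In particular, if $x\in G$ and $y\in K$, then $|y_n-x_n|\le\eta|y-x|$. (For $|y-x|\ge2$ this holds because $\tau$ is small.) Hence $|y_n-x_n|\le L|y'-x'|$ with $L=1/50$. It follows that
$$f^+(z)=\min\Big\{\tau,\inf_{x\in G}(x_n+L|z-x'|)\Big\},\qquad f^-(z)=\max\Big\{-\tau,\sup_{x\in G}(x_n-L|z-x'|)\Big\}$$
are ordered and satisfy (a) and (b), with $Z=D_2\setminus\pi(G)$.

Vitali's lemma gives disjoint balls $B(x_i,r_i)$, with $r_i=r(x_i)>0$, such that the balls $B(x_i,5r_i)$ cover all the balls $B(x,r(x))$. Each $B(x_i,r_i)$ carries an unnormalized excess of at least $\delta_1r_i^d$. So $\sum_ir_i^d\le CE$, and \eqref{ahl} gives $\HH(K\cap\overline B_3\setminus G)\le CE$. This bounds the second term in (c).

We claim that each $z\in Z$ lies in $\pi(B(x,r(x)))$ for some $x$ with $r(x)>0$. Let $x\in K\cap\overline B_3$ minimize $t=|x'-z|$. By \eqref{bil} in $B_8$, we have $t\le8\eta<1/10$. If $t=0$, then $x\notin G$ and the claim holds. Suppose that $t>0$ and $3t>r(x)$. By \eqref{stop} at radius $3t$, there is a point of $K$ within distance $3\eta t<t$ of $(z,x_n)$. It belongs to $B_3$, which contradicts the choice of $x$. Thus $r(x)\ge3t$, and the claim is proved.

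The claim gives $|Z|\le C\sum_ir_i^d\le CE$, and also the last assertion of the lemma. Finally, $\int_{D_2\setminus Z}|\nabla f^+|^2\le C\int_{G}(1-|\nu_n|)\,d\HH\le CE$ and $\int_Z|\nabla f^+|^2\le|Z|$.
\end{proof}

\subsection{Proof of Proposition~\ref{decay}}

Fix $\theta$ and suppose that no $\eps_\theta$ works. After rescaling, we have almost-minimizers $(u_k,K_k)$ in $B_8$, with $0\in K_k$, and numbers $\eps_k\to0^+$ such that
$$\tau_k=8\beta(0,8,e_n)\to0,\qquad E(0,8,e_n)\le\eps_k,\qquad h_k(8)=o(\eps_k),\qquad\J(0,8,e_n)\ge1,$$
for which the conclusion fails. We will find vectors $m_k$ that satisfy the conclusion for large $k$, with $C_0$ independent of $\theta$. We pass to subsequences freely.

\medskip\noindent\textbf{Step 1: Compactness.} Let $f_k^\pm$ and $Z_k$ be given by Lemma~\ref{lip}. Put $f_k=f_k^+$, let $\Gamma_k$ be its graph over $D_2$, and let $K_k^*=K_k\cap Q_2$. Then
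\begin{equation}\label{symdiff}
\HH(K_k^*\triangle\Gamma_k)\le C\eps_k .
\end{equation}
Let $\bar f_k$ be the mean of $f_k$ on $D_2$. The functions $g_k=(f_k-\bar f_k)/\sqrt{\eps_k}$ are bounded in $H^1(D_2)$. They converge to some $g$, weakly in $H^1$ and strongly in $L^2$.

The sets $U_k^\pm=\{x\in B_8:\pm(x_n-f_k^\pm(x'))>0\}$ miss $K_k$ and are star-shaped with respect to $B(\pm4e_n,2)$. Let $a_k^\pm$ be the rigid motions in the definition of $\J(0,8,e_n)$. By \eqref{korn}, the functions $(u_k-a_k^\pm)/\sqrt{\eps_k}$ are bounded in $H^1(U_k^\pm)$. We extend them by vertical reflection across the graph of $f_k^\pm$. This gives functions $v_k^\pm$ which are bounded in $H^1(Q_2)$ and converge to some $v^\pm$, weakly in $H^1$ and strongly in $L^2$. The bounds on $g$ and $v^\pm$ do not depend on $\theta$.

We introduce measures on $Q_2$ and on $D_2$ by
$$\mu_k=\frac1{\eps_k}\Big(W(e(u_k))\,dx+(1-|\nu_n|)\HH|_{K_k^*}\Big),\qquad
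\lambda_k=\frac1{\eps_k}\Big(\pi_\#\big(|\nu_n|\HH|_{K_k^*}\big)-dx'\Big).$$
The $\mu_k$ are bounded. Since $\pi_\#(|\nu_n|\HH|_{\Gamma_k})=dx'$, the signed measures $\lambda_k$ are bounded by \eqref{symdiff}. Let $\mu$ and $\lambda$ be their weak limits. For $\rho<2$ and large $k$,
\begin{equation}\label{split}
\G(u_k,K_k;Q_\rho)=|D_\rho|+\eps_k\big(\mu_k(Q_\rho)+\lambda_k(D_\rho)\big).
\end{equation}

Over $D_2\setminus Z_k$, the surface part of $\mu_k$ projects to $\frac12w_k|\nabla g_k|^2dx'$, where $w_k=2/(1+\sqrt{1+|\nabla f_k|^2})$. The functions $w_k\mathbf 1_{D_2\setminus Z_k}$ are bounded and tend to $1$ in measure. Weak lower semicontinuity therefore gives
\begin{equation}\label{lsc}
\mu\ge\mu_0:=\tfrac12|\nabla g|^2\,\HH|_{\{x_n=0\}}+\sum_\pm W(e(v^\pm))\mathbf 1_{Q_2^\pm}\,dx .
\end{equation}

\medskip\noindent\textbf{Step 2: Few oblique lines miss the crack.} Put $a_k=a_k^+-a_k^-$. The condition $\J\ge1$ reads $|a_k(0)|\ge\sqrt8+16|\nabla a_k|$. So $a_k/|a_k(0)|$ converges to a rigid motion $b$ with $|b|\ge1/2$ on $B_8$.

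Fix $\gamma\in(0,1)$ and $z\in D_2$. There is $\xi=(\xi',1)$ with $|\xi'|\le\gamma$ and $b(z,0)\cdot\xi\ne0$. Hence there are a disc $D\Subset D_2$ centered at $z$ and $c>0$ such that $|a_k\cdot\xi|\ge c$ on $D\times\{0\}$ for large $k$. Let $P(x)=x'-x_n\xi'$ be the projection along $\xi$, and let $H_k=D\setminus P(K_k)$. We claim that
\begin{equation}\label{holes}
|H_k|=o(\eps_k).
\end{equation}

Let $\ell>0$ be so small that the segments $\{(y,0)+t\xi:|t|\le\ell\}$, $y\in D$, lie in $Q_2$. Let $T_k$ be the union of those with $y\in H_k$, so that $|T_k|=2\ell|H_k|$. For large $k$ we have $\tau_k<\ell/2$. We apply \eqref{slice} between $(y,0)-t\xi$ and $(y,0)+t\xi$, square, average over $t\in(\ell/2,\ell)$, and integrate over $y\in H_k$. This gives
$$c^2|H_k|\le\frac{C\eps_k}\ell\int_{T_k}\big(|v_k^+|^2+|v_k^-|^2\big)\,dx+C\ell\,\eps_k .$$
In particular $|T_k|\to0$. Since $v_k^\pm$ converge strongly in $L^2$, the integral tends to $0$. So $\limsup_k|H_k|/\eps_k\le C\ell/c^2$. The sets $H_k$ do not depend on $\ell$, and \eqref{holes} follows by letting $\ell\to0$.

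\medskip\noindent\textbf{Step 3: The measure $\lambda$ is nonnegative.} We keep $\xi$ and $D$ from Step 2, and let $\varphi\in\mathcal C_c(D)$ be nonnegative. The map $P$ is injective on $\Gamma_k$. Therefore, for large $k$,
$$D\cap P(\Gamma_k\setminus K_k^*)\subset P(K_k^*\setminus\Gamma_k)\cup H_k .$$
The Jacobian of $P$ on a rectifiable set is $|\nu\cdot\xi|$. The area formula and \eqref{holes} give
$$\int_{\Gamma_k\setminus K_k^*}(\varphi\circ P)\,|\nu\cdot\xi|\,d\HH\le\int_{K_k^*\setminus\Gamma_k}(\varphi\circ P)\,|\nu\cdot\xi|\,d\HH+o(\eps_k).$$
On both sets $|P-\pi|\le\tau_k$. By \eqref{symdiff}, replacing $P$ with $\pi$ produces an error $o(\eps_k)$. Also $\big||\nu\cdot\xi|-|\nu_n|\big|\le\gamma$, and the normals of $K_k^*$ and $\Gamma_k$ agree, up to sign, almost everywhere on their intersection. Hence
$$\int\varphi\,d\lambda_k\ge-\frac\gamma{\eps_k}\int_{K_k^*\triangle\Gamma_k}\varphi\circ\pi\,d\HH-o(1).$$
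This inequality is linear in $\varphi$ and no longer involves $\xi$. By a partition of unity, it holds for every nonnegative $\varphi\in\mathcal C_c(D_2)$. Using \eqref{symdiff} again, we get $\int\varphi\,d\lambda\ge-C\gamma\|\varphi\|_\infty$. Since $\gamma$ is arbitrary, $\lambda\ge0$.

\medskip\noindent\textbf{Step 4: The competitor.} Choose $\rho\in(1,2)$ with two properties. First, $\partial Q_\rho$ is not charged by the weak limits of $\mu_k$ and $|\nabla v_k^\pm|^2dx$, and $\partial D_\rho$ is not charged by those of $|\lambda_k|$ and $|\nabla g_k|^2dx'$. Second, along a subsequence,
$$\sup_k\eps_k^{-1}\HH^{d-1}(Z_k\cap\partial D_\rho)<\infty .$$
Almost every $\rho$ has both properties, by Fatou's lemma and $|Z_k|\le C\eps_k$. The wall
$$\Lambda_k=\{x:\ x'\in\partial D_\rho,\ f_k^-(x')\le x_n\le f_k^+(x')\}$$
then satisfies $\HH(\Lambda_k)\le2\tau_k\HH^{d-1}(Z_k\cap\partial D_\rho)=o(\eps_k)$.

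Let $\tilde g\in H^1(D_2)$ and $\tilde v^\pm\in H^1(Q_2;\R^n)$ agree with $g$ and $v^\pm$ outside compact subsets of $D_\rho$ and $Q_\rho$. We claim that
\begin{equation}\label{upper}
\mu(Q_\rho)+\lambda(D_\rho)\le\frac12\int_{D_\rho}|\nabla\tilde g|^2\,dx'+\sum_\pm\int_{Q_\rho^\pm}W(e(\tilde v^\pm))\,dx .
\end{equation}

Take $\rho'<\rho$ such that these compact sets lie in $D_{\rho'}$ and $Q_{\rho'}$. Take cut-off functions $\chi\in\mathcal C_c^\infty(D_\rho;[0,1])$ and $\zeta\in\mathcal C_c^\infty(Q_\rho;[0,1])$, equal to $1$ on $D_{\rho'}$ and $Q_{\rho'}$. Take smooth functions $\tilde g_k\to\tilde g$ in $H^1(D_2)$ with $\sqrt{\eps_k}\|\tilde g_k\|_\infty\to0$. Define
$$\hat g_k=(1-\chi)g_k+\chi\tilde g_k,\qquad\hat f_k=\bar f_k+\sqrt{\eps_k}\,\hat g_k,\qquad\hat v_k^\pm=(1-\zeta)v_k^\pm+\zeta\tilde v^\pm .$$
The functions $\hat f_k$ are Lipschitz, tend to $0$ uniformly, and equal $f_k^+$ near $\partial D_\rho$. We set
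$$K_k'=(K_k\setminus Q_\rho)\cup\Lambda_k\cup\{(x',\hat f_k(x')):x'\in\overline D_\rho\},$$
$$u_k'=a_k^\pm+\sqrt{\eps_k}\,\hat v_k^\pm\ \text{ in }Q_\rho\cap\{\pm(x_n-\hat f_k(x'))>0\},\qquad u_k'=u_k\ \text{ outside }Q_\rho .$$
Each point of $\partial Q_\rho\setminus\Lambda_k$ belongs to $U_k^+$ or to $U_k^-$, and $u_k'=u_k$ near it. So $(u_k',K_k')$ is a competitor in $B_4$.

The graph of $\hat f_k$ has area at most $|D_\rho|+\frac{\eps_k}2\int_{D_\rho}|\nabla\hat g_k|^2$. Almost-minimality and \eqref{split} give
$$\mu_k(Q_\rho)+\lambda_k(D_\rho)\le\frac12\int_{D_\rho}|\nabla\hat g_k|^2\,dx'+\sum_\pm\int_{Q_\rho\cap\{\pm(x_n-\hat f_k)>0\}}W(e(\hat v_k^\pm))\,dx+o(1).$$
The contributions of $D_{\rho'}$ and $Q_{\rho'}$ converge to the corresponding integrals of $\tilde g$ and $\tilde v^\pm$. In the remaining shells $\tilde g=g$ and $\tilde v^\pm=v^\pm$, so the terms $(\tilde g_k-g_k)\nabla\chi$ and $(\tilde v^\pm-v_k^\pm)\otimes\nabla\zeta$ tend to $0$ in $L^2$. The upper limit of the contribution of the shells is therefore at most $C$ times the mass given to the closed shells by the weak limits of $|\nabla g_k|^2dx'$ and $|\nabla v_k^\pm|^2dx$. This mass tends to $0$ as $\rho'\to\rho$, which proves \eqref{upper}.

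\medskip\noindent\textbf{Step 5: Conclusion.} We use \eqref{upper} with $\tilde g=g$ and $\tilde v^\pm=v^\pm$. Together with \eqref{lsc} and $\lambda\ge0$, it gives $\mu=\mu_0$ in $Q_\rho$. For general $\tilde g$ and $\tilde v^\pm$, it then shows that $g$ is harmonic in $D_\rho$, and that
$$\operatorname{div}\mathbf Ae(v^\pm)=0\ \text{ in }Q_\rho^\pm,\qquad\mathbf Ae(v^\pm)e_n=0\ \text{ on }D_\rho\times\{0\}.$$
Standard estimates for these constant coefficient problems (tangential difference quotients and Korn's inequality for the second one) give
\begin{equation}\label{linear}
\sup_{D_{1/2}}\big(|\nabla g|+|\nabla^2g|\big)+\sup_{Q_{1/2}^\pm}|e(v^\pm)|\le C .
\end{equation}

Let $q=\nabla g(0)$, $s=8\theta$, and $m_k=(-\sqrt{\eps_k}\,q,1)/\sqrt{1+\eps_k|q|^2}$. Then $|m_k-e_n|^2\le C\eps_k$ and $(m_k-e_n)/\sqrt{\eps_k}\to(-q,0)$. Orient $\nu$ so that $\nu_n\ge0$. We have
$$1-|\nu\cdot m_k|\le\tfrac12|\nu-m_k|^2=(1-\nu_n)-(\nu-e_n)\cdot(m_k-e_n)+\tfrac12|m_k-e_n|^2 .$$
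By \eqref{symdiff} and Lemma~\ref{lip}(c),
$$\HH(K_k\cap Q_s)=|D_s|+O(\eps_k),\qquad\int_{K_k\cap Q_s}(\nu-e_n)\,d\HH=\Big(-\int_{D_s}\nabla f_k\,dx',\,0\Big)+O(\eps_k).$$
Since $B_s\subset Q_s$ and $\mu=\mu_0$ in $Q_\rho$, it follows that
\begin{align*}
\limsup_k\frac{s^dE(0,s,m_k)}{\eps_k}&\le\mu_0(\overline Q_s)-\int_{D_s}\nabla g\cdot q\,dx'+\tfrac12|q|^2|D_s|\\
&=\frac12\int_{D_s}|\nabla g-q|^2\,dx'+\sum_\pm\int_{Q_s^\pm}W(e(v^\pm))\,dx\le Cs^{d+1},
\end{align*}
by \eqref{linear}. Thus $E(0,8\theta,m_k)\le C\theta\eps_k$ for large $k$, with $C$ independent of $\theta$. This is a contradiction if $C_0$ is large enough. \qed

\section{Proof of Theorem~\ref{hinge}}\label{s6}

Let $n=2$, $x^\perp=(-x_2,x_1)$, and
$$\Omega=\{|x_2|<1,\ |x_1|<1+2|x_2|\},\qquad\Omega'=\Omega\cup\{1\le|x_2|<2,\ |x_1|<3\}.$$
For $M\ge1$, we minimize $\int_{\Omega'}W(e(v))\,dx+\HH^1(J_v)$ among the functions $v\in GSBD^2(\Omega')$ with $v=\pm Mx^\perp$ on $\{\pm x_2>1\}$. Here $J_v$ is the jump set; see \cite{DM} for this space and its slicing properties. A minimizer $u_M$ exists by \cite{CC}. By \cite{CFI,CCI}, the set $K_M=\Omega\cap\overline{J_{u_M}}$ satisfies $\HH^1(K_M\setminus J_{u_M})=0$, and $(u_M,K_M)$ is a minimizer in $\Omega$ in the sense of Section~\ref{s2}.

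\medskip\noindent\textbf{Step 1: The crack has a hole.} Let $u^0=\pm Mx^\perp$ on $\{\pm x_2>0\}$, which has energy $2$. Let $\chi\in\mathcal C_c^\infty(B_2)$ equal $1$ on $B_1$. For small $\ell$, the function $(1-\chi(x/\ell))u^0$ has energy at most $2-2\ell+CM^2\ell^2$. Hence the minimum is strictly less than $2$.

Write $J=J_{u_M}$, and let $H$ be the set of $s\in(-1,1)$ such that the line $\{x_1=s\}$ misses $J$. For almost every $s\in H$, the second component of $u_M$ passes from $-Ms$ to $Ms$ along that line without jumping. So, for some $c>0$,
$$\int_{\Omega'}W(e(u_M))\,dx\ge2cM^2\int_Hs^2\,ds,\qquad\int_{J\cap\{|x_1|<1\}}|\nu_2|\,d\HH^1\ge2-|H| .$$
Since the energy is less than $2$, we obtain
\begin{multline}\label{hin}
\frac12\int_{\Omega'}W(e(u_M))\,dx+\int_{J\cap\{|x_1|<1\}}(1-|\nu_2|)\,d\HH^1+\HH^1(J\cap\{|x_1|\ge1\})\\
<\int_H(1-cM^2s^2)\,ds\le\frac CM .
\end{multline}
The last integral is positive, so $H\cap\{cM^2s^2<1\}$ has positive measure. Hence there are $s_M\to0$ such that the line $\{x_1=s_M\}$ misses $K_M$.

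\medskip\noindent\textbf{Step 2: The crack becomes flat.} By \eqref{hin}, a subsequence of $(u_M,K_M)$ is rigid as $M\to\infty$. Let $S$ be its limit. By \eqref{hin}, Lemma~\ref{rigid}(b) and (M3), the set $S$ is a union of horizontal sections of $\Omega$, and $\HH^1(S\cap\{|x_1|>1\})=0$. So either $S=\emptyset$ or $S=(-1,1)\times\{0\}$.

Suppose that $S=\emptyset$. Consider the segments $\{(s+2t,t):|t|\le\frac98\}\subset\Omega'$, for $s\in[\frac14,\frac12]$. Their parts in $\{|x_1|\le1\}$ lie in a fixed compact subset of $\Omega$, which misses $K_M$ for large $M$. By \eqref{hin}, the segments therefore miss $J$ for a set of $s$ of measure at least $1/8$. Along these segments, $u_M\cdot(2,1)$ passes from $-Ms$ to $Ms$. This forces an elastic energy of order $M^2$, which is impossible. Hence $S=(-1,1)\times\{0\}$.

\medskip\noindent\textbf{Step 3: Proof of (i).} Fix $\rho\in(0,1/4)$. By Lemma~\ref{goodseq} and Theorem~\ref{epsreg}, there is $s\in(\rho/2,\rho)$ such that, along a subsequence, $K_M$ is a $\mathcal C^1$ graph over the first axis in a fixed neighborhood of $(s,0)$.

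For large $M$, consider the rectangle $R=[s_M,s]\times[-\rho,\rho]$. The set $K_M$ misses its left, top and bottom sides, and crosses its right side once, transversally. If $R$ contained no singular point, $K_M\cap R$ would be a compact one-dimensional manifold with exactly one boundary point. No such manifold exists.

Letting $\rho\to0$, we find singular points $x_M\to0$ along a subsequence. Rescaling $B(x_M,1/2)$ to the unit disc proves (i), by \eqref{hin} and Step 2.

\medskip\noindent\textbf{Step 4: Proof of (ii).} We may decrease $\kappa_0$ in Corollary~\ref{allscales} so that Proposition~\ref{flat}(ii) applies with $\delta=\kappa_0\le1/100$ and $\eta=1/100$. Put
$$r_M=\sup\{r\le1/2:\ \beta(x_M,r)+\omega(x_M,r)>\kappa_0\}.$$
Corollary~\ref{allscales} gives $r_M>0$. Step 2 and \eqref{hin} give $r_M\to0$. We rescale $B(x_M,r_M)$ to $B_1$. Along a subsequence, the rescaled pairs converge in the sense of \eqref{limit} to a global minimizer $(v,F)$ with $0\in F$.

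For every $R>1$, the rescaled pairs satisfy $\beta(0,R)+\omega(0,R)\le\kappa_0$ for large $M$. By Proposition~\ref{flat}(ii), there is a line through $0$ such that, in $B_{R/2}$, each of $F$ and the line lies within distance $R/100$ of the other. Since $R$ is arbitrarily large, $F$ is neither a half-line nor a triple junction.

Suppose that $F$ is a line. Then $v$ solves the traction free problem in each half-plane. The estimate used for \eqref{linear}, together with \eqref{ahl}, gives
$$\sup_{B_{R/4}}|e(v)|^2\le CR^{-2}\int_{B_R}|e(v)|^2\,dx\le C/R\qquad\text{for all }R>0 .$$
So $e(v)=0$. By \eqref{limit}, the rescaled pairs then satisfy $\beta(0,1)+\omega(0,1)\to0$. But by the definition of $r_M$, they satisfy $\beta(0,t)+\omega(0,t)>\kappa_0$ for some $t\in(1/2,1]$, and hence $\beta(0,1)+\omega(0,1)\ge\kappa_0/2$. This contradiction proves (ii). \qed

\section{Appendix}

The following covering lemma for porous sets is standard. We include its short proof.

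\begin{lemma}\label{cover}
Assume that \eqref{ahl} holds for all balls in $B(x_0,8)$ centered on $K$. Let $c,t\in(0,1)$ and $F\subset K\cap\overline B(x_0,1)$. Suppose that, for all $x\in F$ and $\rho\in[t/c,1]$, there is $y\in K\cap B(x,\rho)$ with $\dist(y,F)\ge c\rho/8$. Then $F$ is covered by $Ct^{\sigma-d}$ balls of radius $t$, where $C$ and $\sigma>0$ depend only on $n$, $c$ and the constant in \eqref{ahl}.
\end{lemma}

\begin{proof}
Let $\gamma=c/16$ and $\Phi(\rho)=\HH(K\cap\{\dist(\cdot,F)<\rho\})$. For $\rho\in[t/c,1]$, take a maximal $4\rho$-separated set $x_1,\dots,x_N$ in $F$, with associated points $y_i$. The balls $B(x_i,6\rho)$ cover $\{\dist(\cdot,F)<2\rho\}$, so $\Phi(2\rho)\le CN\rho^d$. The balls $B(y_i,\gamma\rho)$ are disjoint and lie in $\{\gamma\rho\le\dist(\cdot,F)<2\rho\}$, so $\Phi(2\rho)-\Phi(\gamma\rho)\ge C^{-1}N\rho^d$.

Hence $\Phi(\gamma\rho)\le(1-c')\Phi(2\rho)$ for some $c'\in(0,1)$. Iterating from $\rho=1$ gives $\Phi(t)\le Ct^\sigma$. By \eqref{ahl}, a maximal $t$-separated subset of $F$ has at most $Ct^{-d}\Phi(t)$ points.
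\end{proof}

\end{document}
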